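\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\mt}{\mathcal}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Fb}{\overline{\F}_q}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{The sieve for Frobenius and zeta functions of curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The numerator of the zeta function of a typical curve of genus $g$ over $\F_q$ is expected to be irreducible with large Galois group. The large sieve proves such statements when $q>\exp(Cg^2\log g)$. We show that $q>g^C$ is enough, on the whole moduli space $\mt M_g$ and on the hyperelliptic locus. In that range almost every curve has a Galois group of index at most four in the Weyl group, an absolutely simple Jacobian and linearly independent Frobenius angles. We prove the analogue for $L$-functions of quadratic twists of an elliptic curve over $\F_q(t)$, with the conductor in place of the genus. The proof combines a polynomial bound for twisted Betti numbers of mapping class groups and braid groups with the recently obtained zero-free half-plane for Dedekind zeta functions.
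\end{abstract}

\maketitle

\section*{Introduction and statement of the results}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, and let $P_C\in\Z[T]$ be the characteristic polynomial of Frobenius on its Jacobian. For $C$ chosen at random, one expects the roots of $P_C$ to satisfy no relation beyond the functional equation. Chavdarov~\cite{Ch} proved that the Galois group of $P_C$ is typically maximal when $C$ varies in a fixed family with large monodromy and the field grows. Kowalski~\cite{Ko1} made this quantitative with the large sieve. In a hyperelliptic pencil, he bounds the proportion of exceptions by
\begin{equation}\label{kow}
O\bigl(g^2q^{-1/(4g^2+2g+4)}\log q\bigr)
\end{equation}
(see~\cite[Th.~8.15]{Ko2}), and in~\cite{Ko3} he deduces linear independence of the zeros.

The same sieve applies to random walks on arithmetic groups~\cite[Chap.~7]{Ko2}. Jouve~\cite{J1} extended it to cosets and to orthogonal groups, with a view to proving irreducibility of $L$-functions of elliptic curves uniformly in the conductor. For $L$-functions of degree $N$ he obtained in~\cite{J2} the exponent $2/(7N^2-7N+4)$. Related results are in~\cite{CFJ,Zy,BDKL}.

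These arguments use the equidistribution of Frobenius in a finite group of order about $\ell^{2g^2}$. This is why~\eqref{kow} is trivial unless $\log q\gg g^2\log g$, and we know of no earlier result in a substantially wider range. Our purpose is to replace that condition by $\log q\gg\log g$.

\medskip
Let $\mu\geqslant1$ be an integer. Let $P\in\Z[T]$ be monic, with multiset of roots stable under $\alpha\mapsto\mu/\alpha$. We write $R(P)$ for the set of roots with $\alpha^2\neq\mu$. It consists of a certain number $m$ of pairs $\{\alpha,\mu/\alpha\}$. The Galois group of $P$ acts on $R(P)$ through a subgroup $G(P)$ of the Weyl group $W_{2m}=\F_2^m\rtimes\mathfrak S_m$. For $m\geqslant2$ the derived group $W_{2m}'$ has index $4$: it is generated by the even sign changes and the even permutations. We call $P$ \emph{generic} if it is separable and $G(P)\supset W'_{2m}$. For curves we take $\mu=q$.

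\begin{theorem}\label{th-curves}
There is an absolute constant $c>0$ such that the following holds for all $g\geqslant8$ and all prime powers $q$, with absolute implied constants.

$(i)$ Summing over isomorphism classes of curves of genus $g$ over $\F_q$, we have
$$
\sum_{P_C\text{ not generic}}\frac1{|\Aut\, C|}\ \ll\ g\,q^{-c}\sum_{C}\frac1{|\Aut\, C|}\,.
$$

$(ii)$ Let $q$ be odd and $n\in\{2g+1,2g+2\}$. The proportion of monic squarefree $f\in\F_q[t]$ of degree $n$ for which the curve $y^2=f(t)$ has non-generic $P_C$ is $\ll g\,q^{-c}$.

If $P_C$ is generic, then it is irreducible over $\Q$ and the Jacobian of $C$ is absolutely simple. Moreover, if $\sqrt q\,e^{\pm i\theta_j}$ are its roots, then $\theta_1,\dots,\theta_g,\pi$ are linearly independent over $\Q$.
\end{theorem}

Thus almost all curves are generic once $q\geqslant g^{2/c}$. The Betti numbers of $\mt M_g$ grow faster than exponentially, so a condition of this shape is already needed to count the points of $\mt M_g$ by the trace formula and Deligne's bounds (compare~\cite{AEKWZ}). Theorem~\ref{th-curves} is a sample of Theorem~\ref{th-main}, which also gives the uniformity in the conductor for quadratic twists of elliptic curves. We do not obtain the whole of $W_{2g}$, and we do not reach the case of fixed $q$.

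\medskip
The proof has two parts. The first is a sieve, given in the appendix, which only requires the average number of sextuples of eigenvectors of Frobenius modulo $\ell$. It adapts the method of Breuillard and Varj\'u~\cite{BV}, who count orbits of a Galois group by counting roots modulo primes. That method was applied to random matrices in~\cite{Eb,FJSS}. It was conditional on the Riemann hypothesis for Dedekind zeta functions, but a uniform zero-free half-plane is enough. Such a half-plane has been obtained in 2026 preprints of Cureton and Thorner~\cite{CT} and of Liu~\cite{Liu}, following~\cite{OAI}. We quote it as Theorem~\ref{th-qrh}, and Theorem~\ref{th-curves} depends on it.

The second part is the count of eigenvectors, for primes $\ell$ as large as a power of $q$. As in the work of Ellenberg, Venkatesh and Westerland~\cite{EVW}, it amounts to counting points on a cover of the parameter space. The cover has degree exponential in $g$, and so the usual bounds for its Betti numbers are exponential. The main new point is that the $i$-th Betti number is at most $(g\ell)^{Ci}$. We deduce this from Proposition~\ref{pr-betti}, which bounds homology in terms of vectors fixed by products of large subgroups. The closest earlier results are the theorem of Ellenberg and Shusterman~\cite{ES} that vanishing of $H_0$ propagates to the higher homology of braid groups, and Putman's stability theorem for partial level structures~\cite{Pu}.

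\section{Estimates for the Betti numbers}\label{sec-betti}

This section is purely topological. Representations are complex and finite dimensional.

\subsection{Two families of groups}
We treat two cases together.
\begin{itemize}
\item[(a)] $\Sigma_n$ is the boundary connected sum of $n$ one-holed tori, placed in a row and numbered $1,\dots,n$. The group $G_n$ is its mapping class group, the boundary being fixed pointwise.
\item[(b)] An integer $s\geqslant0$ is fixed. $\Sigma_n$ is the boundary connected sum of a disc with $s$ punctures and of a row of $n$ discs, numbered $1,\dots,n$, each with one marked point. The group $G_n$ is the braid group of the $n$ marked points in $\Sigma_n$.
\end{itemize}
We have $1=G_0\subset G_1\subset\dots\subset G_n$. For an interval $I\subset[1,n]$ of integers, let $G_I\subset G_n$ be the mapping class group, respectively the braid group, of the union of the summands numbered by $I$. Groups attached to disjoint intervals commute, and $G_{[t+1,n]}$ commutes with $G_t$.

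Fix $n\geqslant1$. Put $\kappa=(12n)^6$ in case (a) and $\kappa=n+s$ in case (b). We write $h_i(m,V)=\dim H_i(G_m;V)$.

\begin{lemma}\label{lm-known}
Let $1\leqslant m\leqslant n$ and let $V$ be a representation of $G_m$.

$(i)$ If $m\geqslant 2i+1$, the cokernel of $H_i(G_{m-1};V)\to H_i(G_m;V)$ has dimension at most $\sum_{j=1}^i h_{i-j}(m-j-1,V)$.

$(ii)$ We have $\sum_i h_i(m,V)\leqslant\kappa^m\dim V$.
\end{lemma}

\begin{proof}
$(i)$ There is an $(m-3)/2$-connected semi-simplicial set $Z$ with an action of $G_m$ which is transitive on $j$-simplices for $0\leqslant j<m$, with stabilizers conjugate to $G_{m-j-1}$. See~\cite[\S5.6]{RW}; the connectivity comes from~\cite{HV} in case (a) and from~\cite[Prop.~7.2]{HW} in case (b). As $Z$ is $(i-1)$-connected, the equivariant homology $H_i^{G_m}(Z;V)$ surjects onto $H_i(G_m;V)$. The skeleta filter $H_i^{G_m}(Z;V)$ by subquotients of $H_{i-j}(G_{m-j-1};V)$ for $0\leqslant j\leqslant i$. The first step of the filtration is the image of $H_i(G_{m-1};V)$. This gives $(i)$.

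$(ii)$ In case (a), $G_m$ is a central extension by $\Z$ of the mapping class group $\Mod_{m,*}$ of a closed surface with a marked point. The latter acts with finite stabilizers on a contractible cell complex. The orbits of cells are the ribbon graphs of genus $m$ with one boundary cycle and all valences at least $3$ (see~\cite{Har}). Each such graph comes from a pairing of the sides of a polygon with at most $12m-6$ sides, so there are at most $\frac12(12m)^{6m}$ of them. The central extension costs a factor $2$, by the Hochschild--Serre spectral sequence.

In case (b), the homology of $G_m$ is a quotient of that of the pure braid group, which has finite index. That group is an iterated extension of free groups of ranks $s,\dots,s+m-1$. The same spectral sequence gives the bound $(s+1)\cdots(s+m)\dim V$.
\end{proof}

\subsection{Upper bounds for twisted homology}
Let $V$ be a representation of $G_m$. Call a family of disjoint subintervals of $[1,m]$ \emph{$i$-admissible} if it has at most $i+1$ members and leaves at most $2i$ integers uncovered. The empty family is allowed. Let $R_i(m,V)$ be the maximum, over such families, of the dimension of the space of vectors fixed by all the corresponding groups $G_I$.

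\begin{proposition}\label{pr-betti}
If $V$ is a representation of $G_n$ with finite image, then for all $i\geqslant0$
$$
\dim H_i(G_n;V)\leqslant(2\kappa^2+4n)^i\,R_i(n,V)\,.
$$
\end{proposition}

\begin{proof}
Put $\Lambda=2\kappa^2+4n$. We prove by induction on $i$ that $h_i(m,V)\leqslant\Lambda^iR_i(m,V)$ for all $m\leqslant n$ and all representations $V$ of $G_m$ with finite image. For $i=0$ this holds because coinvariants and invariants have the same dimension. Let $i\geqslant1$. If $m\leqslant2i$, then $R_i(m,V)=\dim V$ and Lemma~\ref{lm-known}$(ii)$ applies. So assume $m>2i$.

For $2i\leqslant t\leqslant m$, let $V_t$ be the subspace fixed by $G_{[t+1,m]}$, with $V_m=V$. It is a representation of $G_t$. Let $F_t$ be the image of
$$
\iota_t\colon H_i(G_t;V)\longrightarrow H_i(G_m;V)\,.
$$
An element $\gamma\in G_{[t+1,m]}$ commutes with $G_t$, so it acts on $H_i(G_t;V)$ through the coefficients. Inner automorphisms act trivially on $H_i(G_m;V)$, hence $\iota_t\circ\gamma=\iota_t$. Averaging over the finite image of $G_{[t+1,m]}$, we see that $\iota_t$ factors through the projection of $V$ onto $V_t$. Therefore $F_t$ is the image of $H_i(G_t;V_t)$.

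For $t>2i$, the space $F_{t-1}$ contains the image of $H_i(G_{t-1};V_t)$. So $F_t/F_{t-1}$ is a quotient of the cokernel of $H_i(G_{t-1};V_t)\to H_i(G_t;V_t)$. Since $F_m=H_i(G_m;V)$, Lemma~\ref{lm-known} gives
$$
h_i(m,V)\leqslant\kappa^{2i}\dim V_{2i}+\sum_{t=2i+1}^m\ \sum_{j=1}^i h_{i-j}(t-j-1,V_t)\,.
$$

The single interval $[2i+1,m]$ is $i$-admissible, so $\dim V_{2i}\leqslant R_i(m,V)$. Next, take an $(i-j)$-admissible family in $[1,t-j-1]$ and add to it the interval $[t+1,m]$, if that interval is not empty. The new family has at most $i-j+2\leqslant i+1$ members and leaves at most $2(i-j)+j+1\leqslant2i$ integers uncovered. Hence $R_{i-j}(t-j-1,V_t)\leqslant R_i(m,V)$. By induction,
$$
h_i(m,V)\leqslant\Bigl(\kappa^{2i}+n\sum_{j=1}^i\Lambda^{i-j}\Bigr)R_i(m,V)\leqslant\Lambda^iR_i(m,V)\,.\qedhere
$$
\end{proof}

We also need to pass to the mapping class group $\Mod_g$ of a closed surface.

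\begin{lemma}\label{lm-closed}
Let $g\geqslant2$ and let $V$ be a representation of $\Mod_g$. With $G_g$ as in case {\rm(a)}, we have $\dim H^i(\Mod_g;V)\leqslant\sum_{j\leqslant i}\dim H^j(G_g;V)$.
\end{lemma}

\begin{proof}
The map $H^i(\Mod_g;V)\to H^i(\Mod_{g,*};V)$ is injective. Indeed, following it by the cup product with the Euler class and by integration along the fibres of the universal curve gives multiplication by $2-2g$. Now use repeatedly the Gysin sequence
$$
H^{i-2}(\Mod_{g,*};V)\to H^i(\Mod_{g,*};V)\to H^i(G_g;V)\,.\qedhere
$$
\end{proof}

\section{Local densities for eigenvectors of Frobenius}\label{sec-local}

\subsection{Review of the three families}\label{sec-families}
Let $p$ be the characteristic of $\F_q$. We consider the following parameter spaces $X/\F_q$, each carrying polynomials $P_x$ of a common degree $N$.
\begin{itemize}
\item[(M)] $X=\mt M_g$ with $g\geqslant8$. We put $n=g$, $N=2g$, $\mu=q$, and $P_x=P_C$ for the curve $C$ given by $x$.
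\item[(H)] $p$ is odd and $X$ is the space of monic squarefree polynomials $f$ of degree $n\in\{2g+1,2g+2\}$, with $g\geqslant8$. We put $N=2g$, $\mu=q$, and $P_f=P_C$ for the curve $y^2=f(t)$.
\item[(E)] $p\geqslant5$ and $q$ is a power of $q_0$. We fix an elliptic curve $E/\F_{q_0}(t)$ with a finite place of multiplicative reduction. Let $U\subset\A^1$ be the locus of good reduction. Then $X$ is the space of monic squarefree $f$ of degree $n\geqslant n_0(E)$ with all roots in $U$. The $L$-function of the quadratic twist $E_f/\F_q(t)$ has degree $N=2n+O_E(1)$, independent of $f$. We put $\mu=q^2$ and $P_f=T^NL(E_f,1/T)$.
\end{itemize}
We take $n_0(E)$ large enough that $N\geqslant16$ and that Hall's theorem below applies. In case (E) all constants may depend on $E$; in the other two cases they are absolute.

In each case $X$ is smooth and geometrically connected, of dimension $d$ say. The polynomial $P_x$ is monic with integer coefficients, and its roots have modulus $\sqrt\mu$. We give $X(\F_q)$ the probability measure $\Prob$ with weights proportional to $1/|\Aut\,x|$, which is uniform in cases (H) and (E). Its expectation is denoted $\E$.

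Let $\ell\neq p$ be an odd prime, with $\ell\geqslant\ell_0(E)$ in case (E). There is a lisse sheaf $\mt V$ of $\F_\ell$-vector spaces of rank $N$ on $X$ with a perfect pairing. The pairing is alternating in cases (M) and (H), and symmetric in case (E). The geometric Frobenius $F_x$ at $x\in X(\F_q)$ is a similitude of multiplier $\mu$, with characteristic polynomial $P_x$ modulo $\ell$.

In case (M) the fibre of $\mt V$ is $H^1(C_{\Fb},\F_\ell)$. In the other cases it is
\begin{equation}\label{fibre}
\mathrm{im}\bigl(H^1_c(U_f,\mt F\otimes\chi_f)\to H^1(U_f,\mt F\otimes\chi_f)\bigr)\,.
\end{equation}
Here $U_f$ is $U_{\Fb}$ minus the roots of $f$, and $\chi_f$ is the character of the cover $y^2=f(t)$. In case (H) we take $U=\A^1$ and $\mt F=\F_\ell$. In case (E) we take $\mt F=E[\ell](-1)$; see~\cite[\S6]{Hall}. We write $\rho\leqslant2$ for the rank of $\mt F$ and $s$ for the number of geometric points of $\A^1\setminus U$.

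The geometric monodromy group of $\mt V$ is $Sp(N,\F_\ell)$ in case (M), by~\cite{DM}, and in case (H), by a theorem of Yu (see~\cite{Hall}). In case (E) it contains the derived group $\Omega$ of the orthogonal group, by~\cite[Th.~6.3]{Hall}. Hall allows non-monic $f$, but this enlarges the group at most by the scalars $\pm1$, and $\Omega$ is perfect.

\subsection{Frames}\label{sec-frames}
Let $V$ be an $\F_\ell$-space of dimension $N$ with a nondegenerate symmetric or alternating form. For an $r\times r$ matrix $B$, let $\Phi_B$ be the set of linearly independent $r$-tuples $v=(v_1,\dots,v_r)$ with Gram matrix $B$. For a similitude $F$ and $A\in GL(r,\F_\ell)$, put
$$
\nu_{A,B}(F)=|\{v\in\Phi_B\mid (Fv_1,\dots,Fv_r)=(v_1,\dots,v_r)A\}|\,.
$$
If $F$ has multiplier $\mu$, this vanishes unless ${}^t\!ABA=\mu B$.

\begin{lemma}\label{lm-witt}
If $N\geqslant16$ and $r\leqslant6$, the group $Sp(V)$, respectively $\Omega(V)$, is transitive on each nonempty set $\Phi_B$.
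\end{lemma}

\begin{proof}
The full isometry group is transitive by Witt's theorem. In the orthogonal case, a frame lies in a nondegenerate subspace of dimension at most $12$. Its stabilizer contains the orthogonal group of the complement, on which the determinant and the spinor norm take all four pairs of values. So the stabilizer surjects onto $O(V)/\Omega(V)$.
\end{proof}

Applied to the fibres of $\mt V$, the construction of $\Phi_B$ gives a finite \'etale cover of $X_{\Fb}$. Let $\mt P_B$ be the associated permutation sheaf of $\Q_\ell$-vector spaces. For $r=0$ it is the constant sheaf.

\begin{lemma}\label{lm-frames}
There is a constant $C_0\geqslant1$ such that, for $r\leqslant6$ and $i\geqslant1$,
$$
\dim H^i(X_{\Fb},\mt P_B)\leqslant(n\ell)^{C_0i}\,.
$$
\end{lemma}

\begin{proof}
We first pass to characteristic zero. Let $\mt O$ be the ring of Witt vectors of $\Fb$. In cases (M) and (H), the pair $(X,\mt V)$ is naturally defined over $\mt O$. In case (E) we lift the punctures of $U$ to $\mt O$. The sheaf $\mt F$ is tame because $p\geqslant5$, so it lifts, with its pairing, by Grothendieck's theory of the tame fundamental group~\cite[XIII]{SGA1}. Formula~\eqref{fibre} then defines a lisse lift of $\mt V$, since the cohomology of a tame sheaf on a family of punctured curves is lisse and commutes with base change.

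We use the following comparison theorem. Let $Y/\mt O$ be the complement of a relative normal crossings divisor in a smooth proper scheme or Deligne--Mumford stack. Then a $\Q_\ell$-sheaf on $Y$ with finite monodromy has the same Betti numbers on both geometric fibres. Indeed it is tame along the boundary by Abhyankar's lemma, so the vanishing cycles of its extension by zero are trivial~\cite[XIII, 2.1.11]{SGA7}; see also~\cite[Prop.~7.7]{EVW}. In case (M) we use the compactification $\overline{\mt M}_g$ of~\cite{DM}. In the other cases we apply the theorem to the space of ordered configurations in $U$, with its Fulton--MacPherson compactification (see~\cite[\S7]{EVW} and~\cite[App.~B]{EL}), and take $\mathfrak S_n$-invariants.

Over $\C$, the space $X$ is a classifying space for $\Mod_g$ in case (M), and for the group $G_n$ of case (b) otherwise. The representation $\C[\Phi_B]$ is self-dual and has finite image. By Proposition~\ref{pr-betti} and Lemma~\ref{lm-closed}, it is now enough to prove
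\begin{equation}\label{orbits}
R_i(n,\C[\Phi_B])\leqslant\ell^{O(i+1)}\qquad(i\geqslant0)\,.
\end{equation}
So let $I_1,\dots,I_u$ be an $i$-admissible family. We must bound the number of orbits of $\Gamma=G_{I_1}\times\dots\times G_{I_u}$ on $\Phi_B$. We use the following remark. For any symplectic $\F_\ell$-space $W$, the group $Sp(W)$ has at most $\ell^{2k^2}$ orbits on $W^k$. Indeed, by Witt's theorem, an orbit is determined by the space of linear relations among the $k$ vectors and by their Gram matrix.

In case (M), the fibre $V$ is the sum of $n$ planes, one for each torus. The group $G_I$ acts as the full symplectic group on the sum of the planes numbered by $I$, and trivially on the others. The uncovered planes have total dimension at most $4i$. So $\Gamma$ has at most $\ell^{4ir+2r^2u}$ orbits on $V^r$.

In cases (H) and (E), the fundamental group of $U_f(\C)$ is free on $s$ loops around the punctures and $n$ loops around the roots of $f$. The latter act by $-1$ on the stalk $M=\F_\ell^\rho$ of $\mt F\otimes\chi_f$. As a $\Gamma$-module, $V$ is a submodule of a quotient of the space of cocycles $Z^1=M^s\oplus M^n$. It therefore suffices to count orbits on $(Z^1)^r$. The standard braid generator, or its inverse, acts on two consecutive coordinates of $M^n$ by
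$$
(c_j,c_{j+1})\mapsto(2c_j-c_{j+1},\,c_j)
$$
and fixes all other coordinates. Thus $M^I$ is the sum of $\rho$ copies of the Burau representation $\F_\ell^I$ of $G_I$ at $-1$.

Shorten each interval by at most one element so that it has odd length. This can only increase the number of orbits. If $|I|$ is odd, $\F_\ell^I$ is the direct sum of the fixed line of constant vectors and of the hyperplane $W_I$ defined by $\sum(-1)^jc_j=0$. The image of $G_I$ in $GL(W_I)$ is the full symplectic group, by A'Campo's theorem~\cite[Th.~1]{AC}, because $\ell$ is odd. Hence $Z^1$ is the sum of the spaces $W_I^\rho$ and of a trivial module of dimension at most $\rho(s+2i+2u)$. The number of orbits on $(Z^1)^r$ is at most
$$
\ell^{\,r\rho(s+2i+2u)+2r^2\rho^2u}\,.
$$
Since $u\leqslant i+1$, this proves~\eqref{orbits} in all cases.
\end{proof}

\subsection{The average number of eigenframes}

\begin{proposition}\label{pr-local}
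Assume $q\geqslant(n\ell)^{4C_0}$. For all $r\leqslant6$ and all $A$, $B$, we have
$$
\E\bigl(\nu_{A,B}(F_x)\bigr)\leqslant1+O(q^{-1/4})\,.
$$
\end{proposition}

\begin{proof}
We may assume that $\Phi_B$ is nonempty and ${}^t\!ABA=\mu B$. Let $\deg\colon\pi_1(X)\to\hat\Z$ be the degree map, normalized by $\deg F_x=1$. An element $\gamma\in\pi_1(X)$ acts on $V$ with multiplier $\mu^{\deg\gamma}$. Hence $v\mapsto\gamma vA^{-\deg\gamma}$ is a continuous action of $\pi_1(X)$ on $\Phi_B$. The associated permutation sheaf on $X$ is pure of weight $0$, is geometrically isomorphic to $\mt P_B$, and has trace $\nu_{A,B}(F_x)$ at $x$.

By Lemma~\ref{lm-witt} the geometric action is transitive. So $H_c^{2d}$ is a line on which Frobenius acts by $q^d$. By Poincar\'e duality and Lemma~\ref{lm-frames}, the dimension of $H_c^{2d-i}$ is at most $q^{i/4}$ for $i\geqslant1$. The trace formula and Deligne's bounds~\cite{De} (for stacks, see~\cite{Be,Sun}) give
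$$
\Bigl|\sum_{x\in X(\F_q)}\frac{\nu_{A,B}(F_x)}{|\Aut\,x|}-q^d\Bigr|\leqslant q^d\sum_{i\geqslant1}q^{-i/4}\leqslant2q^{d-1/4}\,.
$$
The case $r=0$ gives the same estimate for the total mass of $X(\F_q)$. Dividing one by the other proves the proposition.
\end{proof}

\section{Statement and proof of the main result}\label{sec-main}

\begin{theorem}\label{th-main}
In each of the cases {\rm(M)}, {\rm(H)} and {\rm(E)} there is a constant $c>0$ such that
$$
\Prob(P_x\text{ is not generic})\ll n\,q^{-c}\,.
$$
The constant $c$ and the implied constant are absolute in cases {\rm(M)} and {\rm(H)}. In case {\rm(E)} they depend only on $E$.
\end{theorem}

\subsection{Proof of the main Theorem}
Put $c=1/(4000C_0)$. The estimate is trivial if $n>q^c$ or if $q$ is bounded. So we assume that $n\leqslant q^c$ and that $q$ is large. Define $L$ by $2L=q^{1/(8C_0)}$. Every prime $\ell\neq p$ in $[L,2L]$ then satisfies the conditions of \S\ref{sec-families} and of Proposition~\ref{pr-local}.

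We may therefore apply Proposition~\ref{pr-sieve} of the appendix with $\eta\ll q^{-1/4}$ and $h=q$. Since $N\ll n$, we obtain
$$
\Prob(P_x\text{ is not generic})\ll q^{-1/4}+n^8(\log q)\,q^{-1/(256C_0)}\ll q^{-c}\,.
$$
This proves Theorem~\ref{th-main}.\qed

\subsection{Proof of Theorem~\ref{th-curves}}
Parts $(i)$ and $(ii)$ are the cases (M) and (H). The last assertion follows from the next lemma, whose argument is in the spirit of~\cite{Ko3}.

\begin{lemma}\label{lm-li}
Let $P$ be generic of degree at least $16$, with all roots of modulus $\sqrt\mu$. Write $R(P)=\{\sqrt\mu\,e^{\pm i\theta_j}\mid1\leqslant j\leqslant m\}$. Then the elements of $R(P)$ are conjugate over $\Q$, and $\theta_1,\dots,\theta_m,\pi$ are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
The first claim holds because $W'_{2m}$ is transitive. Put $\alpha_j=\sqrt\mu\,e^{i\theta_j}$. Consider the subspace of $\Q^m$ spanned by the integer vectors $(a_j)$ such that $\prod(\alpha_j^2/\mu)^{a_j}$ is a root of unity. It is stable under $G(P)$, acting by signed permutations. This representation of $W'_{2m}$ is irreducible, so the subspace is $0$ or $\Q^m$. In the second case each $\alpha_j$ is $\sqrt\mu$ times a root of unity and $G(P)$ is abelian, which is false.
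\end{proof}

For a curve, the roots $\pm\sqrt q$ occur with even multiplicity. So a generic $P_C$ has all its roots in $R(P_C)$ and is irreducible. For each $e\geqslant1$, the $e$-th powers of the roots are conjugate, and they are distinct by linear independence. Hence the Frobenius polynomial over $\F_{q^e}$ is irreducible, and the Jacobian is simple over $\F_{q^e}$.\qed

\medskip
In case (E), the lemma shows that outside a proportion $O_E(nq^{-c})$ of twists, the $L$-function vanishes to order at most one at the centre, its reduced part in the sense of~\cite{J2} is irreducible, and the angles of that part are linearly independent.

\begin{remarks}
$(i)$ One has $|\Aut\,C|\ll g^4$ in every characteristic~\cite{St}. So Theorem~\ref{th-curves}$(i)$ also holds without the weights, with $c/5$ in place of $c$.

$(ii)$ The index $4$ reflects a limit of the method. The sign of a Frobenius element at $\ell$ depends on all the irreducible factors of $P_x$ modulo $\ell$, while our frames only detect factors of bounded degree. In case (E) the typical group can really be smaller than the Weyl group~\cite{Zy}.

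$(iii)$ The sieve needs primes $\ell$ larger than a power of $N$, and Proposition~\ref{pr-local} needs $\ell$ smaller than a power of $q$. The case of fixed $q$ thus requires a different idea.
\end{remarks}

\subsection{Random walks}
The sieve also applies to the random walks of~\cite{J1}. For a spectral gap $\gamma$, the decay rate obtained there for maximality of the Galois group has order $\gamma/N^2$. For genericity we obtain $\gamma/N$.

Equip $\Z^N$, where $N\geqslant16$, with a nondegenerate symmetric or alternating form. Let $X_k=\alpha\xi_1\cdots\xi_k$, where $\alpha$ is an isometry and the $\xi_j$ are independent with a common law on a finite set $S$ of isometries. Let $b\geqslant2$ bound the operator norms of $\alpha$ and of the elements of $S$. Assume that for every prime $\ell\geqslant\ell_0\geqslant3$ the form is nondegenerate modulo $\ell$, that $S$ generates $Sp$ or $\Omega$ modulo $\ell$, and that the Markov operator has norm at most $e^{-\gamma}$ on functions of mean zero on that group.

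\begin{proposition}
For $k\geqslant12N\gamma^{-1}\log(2\ell_0)$ we have, with $\mu=1$ and an absolute implied constant,
$$
\Prob(\det(T-X_k)\text{ is not generic})\ll N^8k(\log b)\,e^{-\gamma k/(384N)}\,.
$$
\end{proposition}

\begin{proof}
Let $2L=e^{\gamma k/(12N)}$ and $\ell\in[L,2L]$. By Lemma~\ref{lm-witt} and the spectral gap, $X_k$ sends a given element of $\Phi_B$ to another given element with probability at most $|\Phi_B|^{-1}+e^{-\gamma k}$. Hence $\E(\nu_{A,B}(X_k))\leqslant1+\ell^{6N}e^{-\gamma k}\leqslant1+e^{-\gamma k/2}$ for $r\leqslant 6$. Apply Proposition~\ref{pr-sieve} with $h=b^{k+1}$.
\end{proof}

\section{Appendix: A sieve with eigenvectors}

\subsection{The analytic input}

\begin{theorem}[Cureton--Thorner {\cite[Th.~1.1]{CT}}; see also~\cite{Liu}]\label{th-qrh}
For every number field $K$, the Dedekind zeta function $\zeta_K(s)$ has no zero with $\mathrm{Re}\,s>31/32$.
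\end{theorem}

Any absolute constant smaller than $1$ would serve in place of $31/32$; only the exponents would change.

Fix a smooth function $w\geqslant0$ supported in $[1,2]$, with integral $1$. For $L\geqslant3$ and $\ell$ prime, put $\omega(\ell)=L^{-1}w(\ell/L)\log\ell$. Let $a_K(\ell)$ be the number of prime ideals of $K$ of norm $\ell$. Let $d_K$ be the degree of $K$ and $D_K$ its absolute discriminant.

\begin{lemma}\label{lm-pit}
We have $\sum_\ell\omega(\ell)a_K(\ell)=1+O\bigl((d_K+\log D_K)L^{-1/32}\bigr)$.
\end{lemma}

\begin{proof}
Let $\hat w$ be the Mellin transform of $w$, which decays rapidly in vertical strips. By~\cite[\S\S5--6]{LO}, the quantity $\log D_K+d_K\log(|t|+2)$ bounds, up to an absolute constant, both $|\zeta_K'/\zeta_K(-\frac12+it)|$ and the number of nontrivial zeros with ordinate in $[t,t+1]$. Mellin inversion and a shift to the line $\mathrm{Re}\,s=-\frac12$ give
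$$
\sum_{\mathfrak a}\Lambda_K(\mathfrak a)\,w(\mathrm N\mathfrak a/L)=L-\sum_{z}\hat w(z)L^z+O(d_K+\log D_K)\,,
$$
where $z$ runs over the nontrivial zeros. By Theorem~\ref{th-qrh}, the sum over $z$ is $O((d_K+\log D_K)L^{31/32})$. Ideals whose norm is not prime contribute $O(d_K\sqrt L)$ to the left side.
\end{proof}

\subsection{A criterion in the Weyl group}
Let $W_{2m}$ act on a set $R$ made of $m$ pairs. Write $R^{[6]}$ for the set of sextuples of elements taken from six different pairs.

\begin{lemma}\label{lm-group}
If $m\geqslant7$ and $G\subset W_{2m}$ is transitive on $R^{[6]}$, then $G\supset W'_{2m}$.
\end{lemma}

\begin{proof}
The image of $G$ in $\mathfrak S_m$ is $6$-transitive. By the classification of finite simple groups it contains $\mathfrak A_m$ (see~\cite{Cam}). Put $K=G\cap\F_2^m$, and let $G_0\subset G$ be the subgroup preserving each of the first three pairs. By transitivity, $G_0$ surjects onto the group $\F_2^3$ of sign changes of these pairs. Now $G_0/K$ is $\mathfrak A_{m-3}$ or $\mathfrak S_{m-3}$, so its elementary abelian $2$-quotients have order at most $2$. Hence the image of $K$ in $\F_2^3$ has order at least $4$.

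Thus $K$ contains a non-constant vector. Adding to it its image under a suitable $3$-cycle gives a vector of weight $2$. So $K$ contains the group $K_0$ of all vectors of even weight. Finally $G/K_0$ is a subgroup of $W_{2m}/K_0=\F_2\times\mathfrak S_m$ whose projection contains $\mathfrak A_m$. Its derived group is therefore $\mathfrak A_m=W'_{2m}/K_0$.
\end{proof}

\subsection{Self-contained statement}
We use the counts $\nu_{A,B}$ defined in \S\ref{sec-frames}.

\begin{proposition}\label{pr-sieve}
Let $N\geqslant16$ and $\mu\geqslant1$ be integers, and let $h\geqslant2$, $L\geqslant3$, $\eta\geqslant0$. On a finite probability space, let $P\in\Z[T]$ be a random monic polynomial of degree $N$. Assume that its roots have modulus at most $h$ and form a multiset stable under $\alpha\mapsto\mu/\alpha$.

Assume also that for every prime $\ell\in[L,2L]$ not dividing $\mu$, the reduction of $P$ is the characteristic polynomial of a random similitude $F_\ell$ of multiplier $\mu$ of a nondegenerate symmetric or alternating $\F_\ell$-space, and that
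$$
\E\bigl(\nu_{A,B}(F_\ell)\bigr)\leqslant1+\eta
$$
for all $A$ and $B$ of size $2$ or $6$. Then, with an absolute implied constant,
$$
\Prob(P\text{ is not generic})\ll\eta+N^8(\log h)L^{-1/32}\,.
$$
\end{proposition}

\begin{proof}
Put $\delta=N^8(\log h)L^{-1/32}$. We may assume that $\eta$ and $\delta$ are small. All sums below are over primes $\ell\nmid\mu$.

\smallskip
\emph{Step 1: every Galois orbit produces roots modulo primes.}
Let $\Delta=\mu\prod(\alpha-\beta)$, the product being over ordered pairs of distinct roots of $P$. This is a nonzero integer with $\log|\Delta|\ll N^2\log h$. A prime $\ell\nmid\Delta$ is unramified in the splitting field. Reduction modulo a prime above $\ell$ is then injective on the set of roots and commutes with $\alpha\mapsto\mu/\alpha$. The roots that reduce into $\F_\ell$ are the fixed points of the Frobenius element.

Let $O$ be a Galois orbit of tuples of at most six roots, and let $K$ be the field generated by one tuple in $O$. For $\ell\nmid\Delta$, exactly $a_K(\ell)$ elements of $O$ reduce into $\F_\ell$. We have $d_K\leqslant N^6$. The field generated by a single root has root discriminant at most $(2h)^N$, and the root discriminant of a compositum is at most the product of those of its factors. Hence $\log D_K\ll N^7\log h$. The primes dividing $\Delta$ contribute $O(N^6L^{-1}\log|\Delta|)$ to the sum in Lemma~\ref{lm-pit}. Therefore
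\begin{equation}\label{orbit}
\sum_{\ell\nmid\Delta}\omega(\ell)a_K(\ell)\geqslant1-O(\delta)\,.
\end{equation}
The same lemma for $K=\Q$ gives $\sum_\ell\omega(\ell)\leqslant1+O(\delta)$.

\smallskip
\emph{Step 2: separability.}
Let $M_\ell$ be the number of multiple roots of $P$ modulo $\ell$ lying in $\F_\ell$. We claim that $\E(M_\ell)\ll1/\ell$.

If $\lambda\in\F_\ell^\times$ is a multiple root, then $F_\ell$ has a stable plane on which it acts by one of the matrices
$$
A=\lambda\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad A=\lambda\begin{pmatrix}1&1\\0&1\end{pmatrix}.
$$
For that $A$ we have $\sum_B\nu_{A,B}(F_\ell)\geqslant z(A)$, where $z(A)$ is the order of the centralizer of $A$ in $GL(2,\F_\ell)$. Let $y(A)$ be the number of matrices $B$, symmetric or alternating according to the form, with ${}^t\!ABA=\mu B$. Then
$$
\E(M_\ell)\leqslant(1+\eta)\sum_A\frac{y(A)}{z(A)}\,.
$$
If $\lambda^2\neq\mu$, then $y(A)=1$ and $z(A)\geqslant\ell(\ell-1)$, and there are at most $2\ell$ such matrices $A$. There are at most two values of $\lambda$ with $\lambda^2=\mu$. For these, the scalar matrix has $y(A)\leqslant\ell^3$ and $z(A)\gg\ell^4$. For the other matrix the equation reads $B_{11}=B_{12}+B_{21}=0$, so that $y(A)=\ell$, while $z(A)=\ell(\ell-1)$. This proves the claim.

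If $P$ has a multiple root, then~\eqref{orbit}, applied to the orbit of that root, gives $\sum_\ell\omega(\ell)M_\ell\geqslant\frac12$. By Markov's inequality,
\begin{equation}\label{sep}
\Prob(P\text{ is not separable})\ll L^{-1}\leqslant\delta\,.
\end{equation}

\smallskip
\emph{Step 3: transitivity.}
Let $N_\ell$ be the number of sextuples $(\lambda_1,\dots,\lambda_6)$ of distinct roots of $P$ in $\F_\ell$ such that $\lambda_i\lambda_j\neq\mu$ for all $i$ and $j$, including $i=j$. For such a sextuple there are at least $(\ell-1)^6$ ways to choose nonzero eigenvectors $v_i$ with eigenvalues $\lambda_i$. These vectors are independent. Their Gram matrix is zero, because $(\lambda_i\lambda_j-\mu)\langle v_i,v_j\rangle=0$. Summing over the $(\ell-1)^6$ invertible diagonal matrices $A$ of size $6$, we get
$$
\E(N_\ell)\leqslant(\ell-1)^{-6}\sum_A\E\bigl(\nu_{A,0}(F_\ell)\bigr)\leqslant1+\eta\,.
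$$

Suppose that $P$ is separable. Then $R(P)$ has at least $N-2\geqslant14$ elements, so $R(P)^{[6]}$ is nonempty. Let $\tau\geqslant1$ be the number of its Galois orbits. For $\ell\nmid\Delta$, the elements of $R(P)^{[6]}$ that reduce into $\F_\ell$ give distinct sextuples counted by $N_\ell$. Applying~\eqref{orbit} to one orbit, or to two if possible, gives
$$
\sum_\ell\omega(\ell)N_\ell\geqslant\min(\tau,2)\,(1-O(\delta))\,.
$$
Taking expectations, we find
$$
\Prob(P\text{ is separable})+\Prob(P\text{ is separable and }\tau\geqslant2)\leqslant1+O(\eta+\delta)\,.
$$
By~\eqref{sep}, the first term is $1-O(\delta)$, so the second is $O(\eta+\delta)$. Hence, outside an event of probability $O(\eta+\delta)$, the polynomial $P$ is separable and $\tau=1$. It is then generic by Lemma~\ref{lm-group}.
\end{proof}

\end{document}
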